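\documentclass[10pt]{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\one}{{\bf 1}}
\newcommand{\cA}{\mathcal A}

\title[Boundary Harnack inequality in metric spaces]{The boundary Harnack inequality for parabolic minimizers in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a scale invariant boundary Harnack inequality for nonlinear problems in uniform domains of a metric space with a doubling measure and a Poincar\'e inequality. It holds for every $1<p<\infty$, both for $p$-harmonic functions and for the parabolic minimizers of Trudinger's equation, which is the heat equation when $p=2$. We also obtain it for $p$-Laplace type operators with measurable coefficients in all Euclidean uniform domains, and hence in all NTA domains. The proof introduces De Giorgi classes for pairs of functions and gives a bound for their quotient that is valid in arbitrary open sets.
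\end{abstract}

\maketitle

{\small
\noindent{\it MSC:} 30L99, 31E05, 31B25, 35J92, 35K55.
{\it Keywords:} boundary Harnack inequality; De Giorgi class; doubling measure; NTA domain; parabolic minimizer; $p$-harmonic function; Poincar\'e inequality; uniform domain.
}

\section{Introduction}

This paper concerns the boundary behavior of positive solutions of
\begin{equation}\label{eq}
\frac{\partial (u^{p-1})}{\partial t}-\dive\bigl(|\nabla u|^{p-2}\nabla u\bigr)=0,\qquad 1<p<\infty,
\end{equation}
and of their variational counterparts in a metric space with a doubling measure and a Poincar\'e inequality. For $p=2$ this is the heat equation, and its stationary solutions are the $p$-harmonic functions. We show that all positive solutions which vanish on a piece of the boundary of a uniform domain $\Om$ decay there at the same rate. More precisely, suppose that a parabolic minimizer $u>0$ and a $p$-harmonic function $h>0$ vanish on the boundary near $\xi\in\partial\Om$. If $a$ is a point whose distances from $\xi$ and from $\partial\Om$ are comparable to $r$, then
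\[
\frac1C\,\frac{u(a,t-r^p)}{h(a)}\le \frac{u(x,t)}{h(x)}\le C\,\frac{u(a,t+r^p)}{h(a)},
\qquad x\in\Om\cap B(\xi,r),
\]
with $C$ independent of $u$, $h$, $\xi$ and $r$; see Theorem~\ref{main}. The elliptic and the parabolic boundary Harnack inequalities follow (Corollaries~\ref{corell} and~\ref{corpar}). The same results hold for $p$-Laplace type operators with measurable coefficients in $\R^n$ (Corollary~\ref{corA}).

The interior theory is by now well understood. Kinnunen, Marola, Miranda and Paronetto~\cite{KMMP} proved Harnack's inequality for parabolic De Giorgi classes of order $2$ in metric spaces. Marola and Masson~\cite{MM} proved it for the minimizers of \eqref{eq}. The converse problem raised in \cite{KMMP} was solved by Elenius and Kinnunen~\cite{EK}, who showed that Harnack's inequality for \eqref{eq} characterizes the doubling property and the Poincar\'e inequality. It is natural to ask whether the same two assumptions also govern the behavior at the boundary. The classes of \cite{KMMP} cannot decide this, since the boundary Harnack inequality fails for $Q$-quasiminimizers whenever $Q>1$; see Remark~\ref{remQ}.

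For linear equations the answer is known. The inequality was proved by Caffarelli--Fabes--Mortola--Salsa~\cite{CFMS} for measurable coefficients in Lipschitz domains, by Jerison--Kenig~\cite{JK} in nontangentially accessible (NTA) domains, and by Aikawa~\cite{Aik} in uniform domains. For parabolic equations see Fabes--Garofalo--Salsa~\cite{FGS}, and for Dirichlet spaces see Gyrya--Saloff-Coste~\cite{GSC} and Barlow--Murugan~\cite{BM}. These proofs depend on Green functions, harmonic measure or the superposition of solutions.

Much less is available in the nonlinear case. For $p$-harmonic functions the inequality is due to Aikawa, Kilpel\"ainen, Shanmugalingam and Zhong~\cite{AKSZ} in $C^{1,1}$ domains, and to Lewis and Nystr\"om~\cite{LN1,LN2} in Lipschitz domains. Reifenberg flat domains are treated in \cite{LLN}. The method of Lewis and Nystr\"om rests on the estimate $|\nabla u|\approx u/\dist(\cdot,\partial\Om)$, which allows one to linearize the equation. Such an estimate is not available in a general NTA domain, nor for measurable coefficients. To the best of our knowledge the boundary Harnack inequality was open in both cases for $p\ne2$ and $n\ge3$. In metric spaces, Aikawa and Shanmugalingam~\cite{AS} proved a Carleson estimate, which bounds one solution but does not compare two. For the evolutionary $p$-Laplace equation, Avelin, Kuusi and Nystr\"om~\cite{AKN} have a Carleson estimate in NTA domains and a boundary Harnack inequality in $C^{1,1}$ domains. In a metric space even the case $p=2$ is nonlinear, because the energy need not be a quadratic form.

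Our argument does not linearize. We run De Giorgi's iteration on the sets $\{u>kh\}$. Comparing $u$ with a single multiple $kh$ controls only the difference of the lengths of their gradients. However, every multiple of $h$ is a solution, and the gradient of $u$ cannot match those of several different multiples unless both gradients are small. Using several values of $k$ therefore controls the full energy of both functions on $\{u>kh\}$. The price is a power of the distance between the levels, which the iteration can afford. The outcome, Theorem~\ref{quot}, needs no assumption on the domain. Geometry enters only afterwards, to bound a small negative moment of $h$ and of $u$.

Some ingredients have a history. Playing fast decay in a thin boundary layer against a polynomial lower bound from Harnack chains is the mechanism of the linear proofs of Bass--Burdzy~\cite{BaBu} and De Silva--Savin~\cite{DS}. Convex combinations are standard competitors in the metric theory~\cite{BB,MM}. Cheeger's uniqueness proof~\cite{Che} also exploits the equality of the lengths of two gradients. The time derivative is handled by the convexity argument of Alt and Luckhaus~\cite{AL}. We prove that the quotient is bounded, not that it is continuous up to the boundary. In our generality continuity is false (Remark~\ref{remC}), and for the $p$-Laplacian in Euclidean NTA domains we leave it open.

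Section~\ref{secPrel} fixes the setting and contains the geometric and algebraic lemmas. Section~\ref{secDG} introduces the relative De Giorgi classes and shows that pairs of minimizers belong to them. The bound for the quotient is established in Section~\ref{secBdd}, and the boundary Harnack inequality in Section~\ref{secBH}.

\section{Preliminaries}\label{secPrel}

Throughout, $1<p<\infty$ and $(X,d)$ is a complete geodesic metric space. The Borel measure $\mu$ is positive and finite on balls and satisfies $\mu(2B)\le c_d\,\mu(B)$. We put $N=\log_2c_d$ and $\nu=\mu\otimes\mathcal L^1$. We assume the weak $(1,p)$-Poincar\'e inequality
\[
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le c_P\,r\Bigl(\frac1{\mu(\lambda_PB)}\int_{\lambda_P B}g^p\,d\mu\Bigr)^{1/p}
\]
for all balls $B$ of radius $r$, all integrable $f$ and all upper gradients $g$ of $f$. The numbers $p,c_d,c_P,\lambda_P$ are called the \emph{data}. It is no real restriction that $X$ is geodesic: the other assumptions make $d$ bi-Lipschitz equivalent to its length metric, which has the same upper gradients.

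We use the Newtonian spaces $N^{1,p}$ as in Bj\"orn--Bj\"orn~\cite{BB}, and $g_f$ is the minimal $p$-weak upper gradient of $f$. The space $N^{1,p}_0(U)$ consists of the functions of $N^{1,p}(X)$ that vanish outside $U$. The following facts are in \cite[Chapters 2, 4 and 5]{BB}.

\begin{itemize}
\item[(a)] We have $g_f=g_v$ a.e.\ on $\{f=v\}$. If $\zeta$ is Lipschitz and $0\le\zeta\le1$, then
\begin{equation}\label{convex}
g_{(1-\zeta)f+\zeta v}\le(1-\zeta)g_f+\zeta g_v+|f-v|\,g_\zeta\quad\text{a.e.}
\end{equation}
\item[(b)] If $U$ is open, then the space $\Lip_c(U)$ of Lipschitz functions with compact support in $U$ is dense in $N^{1,p}_0(U)$.
\item[(c)] There is $q>p$ such that $\|\phi\|_{L^q}\le C(\|g_\phi\|_{L^p}+\|\phi\|_{L^p})$ for $\phi\in N^{1,p}_0(B)$, whenever $B$ has radius $1$ and $\mu(B)=1$. Here $q$ and $C$ depend only on the data.
\end{itemize}

Time dependent functions are taken in the Bochner spaces $L^p(I;N^{1,p})$, and $g_u$ is computed on each time slice. By (a), the map $f\mapsto f_+$ is continuous on $N^{1,p}$, so truncation preserves these spaces. With $\kappa=2-p/q>1$, fact (c) and H\"older's inequality give
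\begin{equation}\label{sobolev}
\iint|\phi|^{\kappa p}\,d\nu\le C\Bigl(\esssup_{t\in I}\int|\phi|^p\,d\mu\Bigr)^{\kappa-1}\iint\bigl(g_\phi^p+|\phi|^p\bigr)\,d\nu
\end{equation}
for $\phi\in L^p(I;N^{1,p}_0(B))$ and $B$ as in (c).

Let $\Om\ne X$ be open and write $\delta(x)=\dist(x,X\setminus\Om)$. Curves are parametrized by arc length. The set $\Om$ is an \emph{$A_0$-uniform domain}, $A_0\ge1$, if any $x,y\in\Om$ are joined by a curve $\gamma:[0,\ell]\to\Om$ with
\[
\ell\le A_0\,d(x,y)\qquad\text{and}\qquad \min\{s,\ell-s\}\le A_0\,\delta(\gamma(s))\quad\text{for all }s.
\]
Every NTA domain in $\R^n$ is uniform. We need only the following weaker property.

\begin{definition}\label{john}
Let $\xi\in\partial\Om$, $r>0$ and $A\ge1$. A point $a\in\Om$ is an \emph{$A$-center for $(\xi,r)$} if $\delta(a)\ge r/A$ and every $x\in\Om\cap B(\xi,4r)$ is joined to $a$ by a curve $\gamma:[0,\ell]\to\Om$ with $\gamma(0)=x$, $\ell\le Ar$ and $\delta(\gamma(s))\ge s/A$ for all $s$.
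\end{definition}

\begin{lemma}\label{uniform}
Let $\Om$ be $A_0$-uniform, $\xi\in\partial\Om$ and $0<r<\diam\Om$. Then there is $a\in B(\xi,r)$ with $\delta(a)\ge r/(4A_0)$. Every such point is a $40A_0^3$-center for $(\xi,r)$.
\end{lemma}

\begin{proof}
Take $x\in\Om\cap B(\xi,r/2)$ and $y\in\Om$ with $d(x,y)>r/2$. On a uniform curve from $x$ to $y$, the point $a=\gamma(r/4)$ has the first property.

Now let $a$ be any such point, and let $\gamma$ be a uniform curve from $x\in\Om\cap B(\xi,4r)$ to $a$. Then $\ell\le5A_0r$. If $\ell-s\le r/(8A_0)$, then $\delta(\gamma(s))\ge r/(8A_0)$. Otherwise $\delta(\gamma(s))\ge A_0^{-1}\min\{s,r/(8A_0)\}$. Since $s\le 5A_0r$, in both cases $\delta(\gamma(s))\ge s/(40A_0^3)$.
\end{proof}

The next lemma is the usual consequence of porosity.

\begin{lemma}\label{layer}
If $(\xi,r)$ has an $A$-center, then there are $\alpha,C>0$, depending only on $A$ and $c_d$, such that
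\[
\int_{\Om\cap B(\xi,2r)}(r/\delta)^{\alpha}\,d\mu\le C\mu(B(\xi,r)).
\]
\end{lemma}

\begin{proof}
Write $\Om(t,\rho)=\{x\in\Om\cap B(\xi,\rho):\delta(x)<t\}$, and let $t\le r/(2A)$ and $\rho\le4r$. The curve issuing from $x\in\Om(t,\rho)$ has length at least $\delta(a)-\delta(x)\ge t$. The ball $B(\gamma(t),t/(2A))$ lies in $B(x,2t)$, and on it $t/(2A)<\delta<3t$. Apply this to the points of a maximal $4t$-separated subset of $\Om(t,\rho)$. The resulting balls are disjoint, so the doubling property gives
\[
\mu\bigl(\Om(t/(2A),\rho)\bigr)\le\mu(\Om(t,\rho))\le C\Bigl[\mu\bigl(\Om(3t,\rho+2t)\bigr)-\mu\bigl(\Om(t/(2A),\rho)\bigr)\Bigr].
\]
Put $t_j=(6A)^{-j}r/A$ and $\vartheta=C/(C+1)$. The choice $t=t_j/3$ yields
\[
\mu(\Om(t_{j+1},\rho))\le\vartheta\,\mu(\Om(t_j,\rho+t_j)).
\]
Since $\sum_jt_j<2r$, we obtain $\mu(\Om(t_j,2r))\le\vartheta^j\mu(B(\xi,4r))$. The claim follows for every $\alpha>0$ with $(6A)^\alpha\vartheta<1$.
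\end{proof}

The following elementary fact replaces the uniform convexity that our energies lack.

\begin{lemma}\label{algebra}
Let $M(s)=c_0+c_1s+c_2s^{p-1}+c_3s^p$ with real coefficients. Let $1\le k<l\le2$ and $s_i=k+i(l-k)/5$. Then
\[
|c_3|\le\frac{C(p)}{(l-k)^3}\sum_{i=0}^5|M(s_i)|.
\]
\end{lemma}

\begin{proof}
Let $\tau=(l-k)/5$. There are $s'\in[s_0,s_2]$ and $s''\in[s_3,s_5]$ with
\[
\tau^2M''(s')=M(s_0)-2M(s_1)+M(s_2),\qquad \tau^2M''(s'')=M(s_3)-2M(s_4)+M(s_5).
\]
The function $s^{3-p}M''(s)$ is affine with slope $p(p-1)c_3$, and $s''-s'\ge\tau$.
\end{proof}

We shall also use two iteration lemmas; see \cite[Lemmas 6.1 and 7.1]{Giu}.

\begin{lemma}\label{iter}
{\rm(i)} Let $\varphi\ge0$ be bounded on $[\sigma_0,\sigma_1]$, and let $K\ge0$ and $m>0$. If $\varphi(\sigma)\le\frac12\varphi(\sigma')+K(\sigma'-\sigma)^{-m}$ whenever $\sigma<\sigma'$, then $\varphi(\sigma_0)\le C(m)K(\sigma_1-\sigma_0)^{-m}$.

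{\rm(ii)} Let $y_j\ge0$ satisfy $y_{j+1}\le C^{j+1}y_j^{1+\omega}$ with $C>1$ and $\omega>0$. There is $\e_0=\e_0(C,\omega)\in(0,1)$ such that $y_0\le\e_0$ implies $y_j\to0$.
\end{lemma}

\section{Relative De Giorgi classes and parabolic minimizers}\label{secDG}

Let $V\subset X$ be open and let $I$ be an open interval. We write
\[
B_\rho=B(x_0,\rho),\qquad Q_\rho=Q_\rho(x_0,t_0)=B_\rho\times(t_0-\rho^p,t_0).
\]
Given two functions $f,v\ge0$, we put $S_k=\{f>kv\}$, and $S_k(t)$ is its section at time $t$.

\begin{definition}[Relative De Giorgi classes]\label{defDG}
A pair $(f,v)$ of nonnegative functions in $L^p_{\rm loc}(I;N^{1,p}_{\rm loc}(V))$ belongs to $DG(V,I,\gamma)$ if
\begin{multline}\label{DG}
\esssup_{t_0-\rho^p<t<t_0}\int_{B_\rho\cap S_l(t)}f^p\,d\mu+\iint_{Q_\rho\cap S_l}(g_f+kg_v)^p\,d\nu\\
\le\gamma\Bigl(\frac{k}{l-k}\Bigr)^{3p}\frac1{(R-\rho)^p}\iint_{Q_R\cap S_k}f^p\,d\nu
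\end{multline}
whenever $0<k<l\le2k$, $0<\rho<R$ and $Q_R\Subset V\times I$.
\end{definition}

The class is unchanged when $f$ and $v$ are multiplied by two arbitrary positive constants. For $v=1$ and $p=2$, estimate \eqref{DG} is a weak form of the energy estimate of \cite{KMMP}.

\begin{definition}[Parabolic minimizer]
Let $U\subset X$ be open. A nonnegative function $u\in L^p_{\rm loc}(I;N^{1,p}_{\rm loc}(U))$ is a \emph{parabolic minimizer} in $U\times I$ if
\begin{equation}\label{min}
p\iint u^{p-1}\,\frac{\partial\phi}{\partial t}\,d\nu\le\iint\bigl(g_{u+\phi}^p-g_u^p\bigr)\,d\nu
\qquad\text{for all }\phi\in\Lip_c(U\times I).
\end{equation}
A continuous function $h\in N^{1,p}_{\rm loc}(U)$ is \emph{$p$-harmonic} in $U$ if $\int(g_{h+\phi}^p-g_h^p)\,d\mu\ge0$ for all $\phi\in\Lip_c(U)$.
\end{definition}

This is the definition of \cite{MM}, and for $p=2$ that of \cite{KMMP} with $Q=1$. Positive multiples of parabolic minimizers are parabolic minimizers. So are nonnegative $p$-harmonic functions, regarded as constant in time.

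A parabolic minimizer in $(\Om\cap V)\times I$ is said to \emph{vanish on $\partial\Om\cap V$} if its extension by zero to $V\setminus\Om$ belongs to $L^p_{\rm loc}(I;N^{1,p}_{\rm loc}(V))$. We always use this extension. A nonnegative $p$-harmonic function $h$ which tends to zero at every point of $\partial\Om\cap V$ vanishes in this sense. This follows from Caccioppoli's inequality for $(h-\e)_+$ on letting $\e\to0$.

\begin{prop}\label{member}
Let $\Om$ and $V$ be arbitrary open sets. Let $u$ be a parabolic minimizer in $(\Om\cap V)\times I$, and let $h\ge0$ be $p$-harmonic in $\Om\cap V$. Suppose that both vanish on $\partial\Om\cap V$. Then the pairs
\[
(u,h),\qquad(h,u),\qquad(u,1),\qquad(h,1)
\]
belong to $DG(V,I,\gamma)$, with $\gamma$ depending only on $p$.
\end{prop}

\begin{proof}
Let $(f,v)$ be one of the four pairs, and put $G=g_f+g_v$. Note that $f=0$ outside $\Om$. We divide the proof into three steps.

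{\it Step 1: one level.} Fix $s\in[1,2]$. One of the functions $f$ and $sv$ is a parabolic minimizer, which we call $\tilde u$. The other is $p$-harmonic and independent of time, and we call it $\tilde h$. Let $w=(f-sv)_+$, and define
\[
b_s=(p-1)\int_{sv}^{f}\tau^{p-2}\,|\tau-\tilde h|\,d\tau\quad\text{on }S_s,\qquad b_s=0\quad\text{elsewhere}.
\]
On $S_s$ we have
\begin{equation}\label{bbounds}
c\,f^{p-2}w^2\le b_s\le Cf^p,
\end{equation}
where the lower bound comes from the range $f-w/2\le\tau\le f-w/4$. For fixed $x$, regard $b_s$ as a function of the variable $\tilde u^{p-1}$. Its derivative is $(\tilde u-\tilde h)\one_{S_s}$, which equals $(\tilde u-\tilde h)_+$ if $\tilde u=f$ and $\min\{\tilde u-\tilde h,0\}$ if $\tilde h=f$. Hence this function is convex.

Let $\zeta\in\Lip_c(V)$ and $\chi\in\Lip_c(I)$ take values in $[0,1]$, and set
\[
\psi=\zeta\chi\,(\tilde u-\tilde h)\one_{S_s}=\pm\,\zeta\chi w,\qquad
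\phi_\sigma(x,t)=-\frac1\sigma\int_t^{t+\sigma}\psi(x,\tau)\,d\tau ,
\]
with $\sigma>0$ small. Since $w=0$ outside $\Om$, we have $\psi\in L^p(I;N^{1,p}_0(\Om\cap V'))$ for an open set $V'\Subset V$. By (b), $\psi$ can be approximated in this space by functions in $\Lip_c((\Om\cap V')\times I)$ whose time supports lie in a fixed compact subset of $I$. Their time averages converge to those of $\psi$, and the time derivatives of the averages converge in $L^p$. Hence $\e\phi_\sigma$ is admissible in \eqref{min} for $\tilde u$, for every $\e\in(0,1)$.

A shift in time and the convexity of $b_s$ give
\begin{align*}
\iint\tilde u^{p-1}\frac{\partial\phi_\sigma}{\partial t}\,d\nu
&=\iint\frac{\tilde u^{p-1}(t)-\tilde u^{p-1}(t-\sigma)}{\sigma}\,\psi(t)\,d\nu\\
&\ge\iint\zeta\chi(t)\,\frac{b_s(t)-b_s(t-\sigma)}{\sigma}\,d\nu
=\iint\zeta\, b_s(t)\,\frac{\chi(t)-\chi(t+\sigma)}\sigma\,d\nu.
\end{align*}
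As $\sigma\to0$ we have $\phi_\sigma\to-\psi$ in $L^p(I;N^{1,p})$. Therefore
\[
-p\e\iint b_s\zeta\chi'\,d\nu\le\iint\bigl(g_{\tilde u-\e\psi}^p-g_{\tilde u}^p\bigr)\,d\nu .
\]
The minimality of $\tilde h$ on almost every time slice gives
\[
0\le\iint\bigl(g_{\tilde h+\e\psi}^p-g_{\tilde h}^p\bigr)\,d\nu .
\]
By (a), both integrands on the right vanish a.e.\ outside $S_s$. On $S_s$ the two competitors are convex combinations of $\tilde u$ and $\tilde h$, so \eqref{convex} gives
\begin{align*}
g_{\tilde u-\e\psi}&\le g_{\tilde u}+\e\chi\bigl[\zeta(g_{\tilde h}-g_{\tilde u})+wg_\zeta\bigr],\\
g_{\tilde h+\e\psi}&\le g_{\tilde h}+\e\chi\bigl[\zeta(g_{\tilde u}-g_{\tilde h})+wg_\zeta\bigr].
\end{align*}
Add the two integral inequalities, divide by $p\e$ and let $\e\to0$. Dominated convergence and $w\le f$ yield
\begin{equation}\label{onelevel}
-\iint b_s\zeta\chi'\,d\nu+\iint_{S_s}M(s)\,\zeta\chi\,d\nu\le C\iint_{S_s}G^{p-1}f\,g_\zeta\,\chi\,d\nu,
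\end{equation}
where
\[
M(s)=\bigl(g_f^{p-1}-(sg_v)^{p-1}\bigr)(g_f-sg_v).
\]
At each point, $M$ has the form considered in Lemma~\ref{algebra}, and
\begin{equation}\label{Mprop}
M(s)\ge0,\qquad g_v^p\le Cc_3,\qquad g_f^p\le C\bigl(M(s)+g_v^p\bigr)\qquad\text{for }1\le s\le2 .
\end{equation}
Indeed, $c_3=g_v^p$, and $M(s)\ge c\,g_f^p$ when $g_f\ge4g_v$. The rest of the proof uses only \eqref{bbounds}, \eqref{onelevel} and \eqref{Mprop}.

{\it Step 2: several levels.} Let $1\le k<l\le2$ and $\rho<R$ with $Q_R\Subset V\times I$. Write
\[
E(k,R)=\iint_{Q_R\cap S_k}G^p\,d\nu,\qquad Z(k,R)=\iint_{Q_R\cap S_k}f^p\,d\nu,
\]
and
\[
F(l,\rho)=\esssup_{t_0-\rho^p<t<t_0}\int_{B_\rho\cap S_l(t)}f^p\,d\mu+E(l,\rho).
\]
Choose $\zeta=1$ on $B_\rho$ and $\zeta=0$ outside $B_R$, with $g_\zeta\le2/(R-\rho)$. Let $\chi$ increase linearly from $0$ to $1$ on $[t_0-R^p,t_0-\rho^p]$, equal $1$ until a time $\tau<t_0$, and then decrease to $0$ on an interval whose length we send to zero. Note that $R^p-\rho^p\ge(R-\rho)^p$. For $s\in[k,l]$ we have $S_l\subset S_s\subset S_k$. Since $M\ge0$, \eqref{onelevel} and H\"older's inequality give
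\[
\esssup_{t_0-\rho^p<t<t_0}\int_{B_\rho}b_s\,d\mu+\iint_{Q_\rho\cap S_l}M(s)\,d\nu
\le C\,\frac{E(k,R)^{1-1/p}Z(k,R)^{1/p}}{R-\rho}+C\,\frac{Z(k,R)}{(R-\rho)^p}.
\]
We sum this over the six levels $s_i$ of Lemma~\ref{algebra}. By that lemma and \eqref{Mprop},
\[
G^p\le C(l-k)^{-3}\sum_{i=0}^5M(s_i).
\]
Moreover, on $S_l$ we have $f-kv\ge(l-k)f/2$, so $b_k\ge c(l-k)^2f^p$ there by \eqref{bbounds}. After an application of Young's inequality we arrive at
\begin{equation}\label{preabs}
F(l,\rho)\le\frac12E(k,R)+\frac{C\,Z(k,R)}{(l-k)^{3p}(R-\rho)^p}.
\end{equation}

{\it Step 3: absorption.} We may replace $v$ by $kv$, so it suffices to prove \eqref{DG} with $k=1$. For $0\le\sigma\le\frac12$ put
\[
\varphi(\sigma)=F\bigl(l-\sigma(l-1),\,\rho+\sigma(R-\rho)\bigr).
\]
This function is bounded, by \eqref{preabs} and because $E(1,R)<\infty$. For $\sigma<\sigma'$, the same inequality gives
\[
\varphi(\sigma)\le\frac12\varphi(\sigma')+\frac{C\,Z(1,R)}{(\sigma'-\sigma)^{4p}(l-1)^{3p}(R-\rho)^p}.
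\]
Lemma~\ref{iter}(i) now gives \eqref{DG}.
\end{proof}

\begin{remark}\label{remA}
Let $X=\R^n$, and let $\cA(x,z)$ be measurable in $x$ and continuous in $z$. Assume the usual conditions of \cite{HKM}: for $z\neq z'$ and real $s\ne0$,
\begin{equation}\label{struct}
\begin{gathered}
\cA(x,z)\cdot z\ge\Lambda^{-1}|z|^p,\qquad|\cA(x,z)|\le\Lambda|z|^{p-1},\\
(\cA(x,z)-\cA(x,z'))\cdot(z-z')>0,\qquad\cA(x,sz)=s|s|^{p-2}\cA(x,z).
\end{gathered}
\end{equation}
Then Proposition~\ref{member} holds, with $\gamma=\gamma(p,\Lambda)$, for nonnegative weak solutions $u$ and $h$ of
\begin{equation}\label{Aeq}
\frac{\partial(u^{p-1})}{\partial t}=\dive\cA(x,\nabla u),\qquad\dive\cA(x,\nabla h)=0 .
\end{equation}
Indeed, test the equation of $\tilde u$ with $\phi_\sigma$ and that of $\tilde h$ with $\psi$. The time term is treated exactly as in Step~1. We obtain \eqref{onelevel} with
\[
M(s)=\bigl(\cA(x,\nabla f)-s^{p-1}\cA(x,\nabla v)\bigr)\cdot(\nabla f-s\nabla v).
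\]
This again has the form of Lemma~\ref{algebra}, with $c_3=\cA(x,\nabla v)\cdot\nabla v$. The properties \eqref{Mprop} follow from \eqref{struct} and Young's inequality. Steps~2 and~3 are unchanged.
\end{remark}

\section{Relative De Giorgi classes and local boundedness}\label{secBdd}

In this section we bound the quotient $f/v$ for pairs in $DG(V,I,\gamma)$. For $\eta>0$ we use the notation
\[
\|f\|_{\eta,Q}=\Bigl(\frac1{\nu(Q)}\iint_Q|f|^\eta\,d\nu\Bigr)^{1/\eta}.
\]
The function $\one_{\{f>0\}}/v$ is understood to be $0$ where $f=0$. Dividing $d$ by $R$ and time by $R^p$, and multiplying $\mu$ by a constant, changes neither the data nor the class. Thus we may always arrange that a given cylinder is $Q_1$ and that $\mu(B_1)=\nu(Q_1)=1$.

\begin{lemma}\label{degiorgi}
For each $\eta>0$ there is $\e_0\in(0,1)$, depending only on $\eta$, $\gamma$ and the data, with the following property. Let $(f,v)\in DG(V,I,\gamma)$, $Q_R\Subset V\times I$ and $k\ge1$. If
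\[
\|\one_{\{f>0\}}/v\|_{\eta,Q_R}\le1\qquad\text{and}\qquad\iint_{Q_R\cap S_k}f^p\,d\nu\le\e_0\,\nu(Q_R),
\]
then $f\le2kv$ a.e.\ in $Q_{R/2}$.
\end{lemma}

\begin{proof}
We normalize as above and define, for $j\ge0$,
\[
k_j=(2-2^{-j})k,\qquad\rho_j=\tfrac12+2^{-j-1},\qquad T_j=Q_{\rho_j}\cap S_{k_j},\qquad Z_j=\iint_{T_j}f^p\,d\nu .
\]
Let $\zeta$ be a Lipschitz cutoff with $\zeta=1$ on $B_{\rho_{j+2}}$, $\zeta=0$ outside $B_{\rho_{j+1}}$ and $g_\zeta\le2^{j+4}$. On the time interval $(t_0-\rho_{j+1}^p,t_0)$ consider
\[
\phi=\zeta\,(f-k_{j+1}v)_+ .
\]
Then
\[
\phi\le f\,\one_{T_{j+1}},\qquad g_\phi\le\bigl(g_f+2k_jg_v+2^{j+4}f\bigr)\one_{T_{j+1}} .
\]
Apply \eqref{DG} with the levels $k_j<k_{j+1}$ and the radii $\rho_{j+1}<\rho_j$. This gives
\[
\esssup_t\int\phi^p\,d\mu+\iint\bigl(g_\phi^p+\phi^p\bigr)\,d\nu\le C^{j+1}Z_j ,
\]
and hence $\iint\phi^{\kappa p}\,d\nu\le(C^{j+1}Z_j)^\kappa$ by \eqref{sobolev}. On $T_{j+2}$ we have
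\[
\phi\ge\Bigl(1-\frac{k_{j+1}}{k_{j+2}}\Bigr)f\ge2^{-j-3}f .
\]
H\"older's inequality therefore yields
\begin{equation}\label{rec}
Z_{j+2}\le C^{j+1}Z_j\,\nu(T_j)^{1-1/\kappa}.
\end{equation}

It remains to bound $\nu(T_j)$ by a power of $Z_j$, and here the negative moment is used. On $T_j$ we have $f>v$, and in particular $f>0$. Thus
\[
\nu(T_j)\le\Bigl(\iint_{T_j}f^p\,d\nu\Bigr)^{\frac\eta{p+\eta}}\Bigl(\iint_{T_j}v^{-\eta}\,d\nu\Bigr)^{\frac p{p+\eta}}\le Z_j^{\frac{\eta}{p+\eta}} .
\]
Together with \eqref{rec} this shows that
\[
Z_{j+2}\le C^{j+1}Z_j^{1+\omega},\qquad\omega=\Bigl(1-\frac1\kappa\Bigr)\frac\eta{p+\eta}>0 .
\]
By Lemma~\ref{iter}(ii), applied to $y_j=Z_{2j}$, we have $Z_{2j}\to0$ if $\e_0$ is small enough. Hence $\nu(Q_{1/2}\cap S_{2k})=0$.
\end{proof}

We can now prove the local boundedness of the quotient.

\begin{theorem}\label{quot}
Suppose that $(f,v)$ and $(f,1)$ belong to $DG(V,I,\gamma)$. Let $0<\eta<p$ and $Q_R\Subset V\times I$, and assume that $\|\one_{\{f>0\}}/v\|_{\eta,Q_R}<\infty$. Then
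\[
f\le C\,\|f\|_{\eta,Q_R}\,\|\one_{\{f>0\}}/v\|_{\eta,Q_R}\;v\qquad\text{a.e.\ in }Q_{R/4},
\]
where $C$ depends only on $\eta$, $\gamma$ and the data.
\end{theorem}

\begin{proof}
We first bound $f$ itself. Let $Q_\sigma(x,t)\Subset V\times I$ and let $c^p>\e_0^{-1}\|f\|_{p,Q_\sigma(x,t)}^p$. Lemma~\ref{degiorgi} applies to the pair $(f/c,1)$ with $k=1$. It follows that
\begin{equation}\label{sup}
\esssup_{Q_{\sigma/2}(x,t)}f\le C\|f\|_{p,Q_\sigma(x,t)} .
\end{equation}

Normalize so that $R=1$ and $\nu(Q_1)=1$, and put $\varphi(\rho)=\esssup_{Q_\rho}f$. Let $\frac12\le\rho<\rho'\le1$ and $\sigma=\rho'-\rho$. For $(x,t)\in Q_\rho$, the cylinder $Q_\sigma(x,t)$ lies in $Q_{\rho'}$ and has measure at least $c\,\sigma^{N+p}$. Countably many of the cylinders $Q_{\sigma/2}(x,t)$ cover $Q_\rho$. Thus \eqref{sup} shows that $\varphi(3/4)<\infty$. It also shows that, for $\rho'\le3/4$,
\[
\varphi(\rho)\le C\sigma^{-\frac{N+p}p}\,\varphi(\rho')^{1-\frac\eta p}\,\|f\|_{\eta,Q_1}^{\eta/p}
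\le\frac12\varphi(\rho')+C\sigma^{-\frac{N+p}\eta}\|f\|_{\eta,Q_1}.
\]
Lemma~\ref{iter}(i) gives
\begin{equation}\label{supeta}
\esssup_{Q_{1/2}}f\le C\|f\|_{\eta,Q_1}.
\end{equation}

We may assume that $f$ does not vanish a.e.\ in $Q_{1/2}$. Multiply $f$ and $v$ by constants so that
\[
\esssup_{Q_{1/2}}f=1\qquad\text{and}\qquad\|\one_{\{f>0\}}/v\|_{\eta,Q_{1/2}}=1 .
\]
Then $f>0$ and $v<1/k$ a.e.\ on $Q_{1/2}\cap S_k$. By Chebyshev's inequality,
\[
\iint_{Q_{1/2}\cap S_k}f^p\,d\nu\le\nu(Q_{1/2}\cap S_k)\le k^{-\eta}\,\nu(Q_{1/2}).
\]
With $k=\e_0^{-1/\eta}$, Lemma~\ref{degiorgi} gives $f\le2kv$ a.e.\ in $Q_{1/4}$. We undo the normalization and conclude by \eqref{supeta} and the doubling property.
\end{proof}

By Proposition~\ref{member}, this theorem applies to both $u/h$ and $h/u$ near the boundary of an arbitrary open set.

\section{Relative De Giorgi classes and boundary Harnack inequality}\label{secBH}

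To estimate the moments in Theorem~\ref{quot} we use the interior Harnack inequality of Marola and Masson~\cite{MM}, in the following form. There are $C_H,\lambda\ge2$, depending only on the data, such that every positive continuous parabolic minimizer $u$ in $B(x,\lambda\rho)\times(t-\lambda\rho^p,t+\lambda\rho^p)$ satisfies
\begin{equation}\label{harnack}
u(x,t)\le C_H\,u(y,t+\rho^p)\qquad\text{whenever }d(x,y)\le\rho .
\end{equation}
For solutions of \eqref{Aeq} this is a theorem of Trudinger~\cite{Tru}; see also \cite{KK}. In that case the constants depend only on $n$, $p$ and $\Lambda$.

\begin{lemma}\label{chain}
Let $a$ be an $A$-center for $(\xi,r)$, and put $L=A+5$. Let $u$ be a positive continuous parabolic minimizer in $(\Om\cap B(\xi,Lr))\times(t_0-2r^p,t_0+2r^p)$. Let $x\in\Om\cap B(\xi,2r)$, and let $t,t'\in[t_0-r^p,t_0+r^p]$ satisfy $t'-t\ge r^p/2$. Then
\[
u(x,t)\le C\Bigl(\frac r{\delta(x)}\Bigr)^\beta u(a,t')\qquad\text{and}\qquad u(a,t)\le C\Bigl(\frac r{\delta(x)}\Bigr)^\beta u(x,t'),
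\]
where $C,\beta>0$ depend only on $A$ and the data.
\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to\Om$ be the curve from $x$ to $a$ given by Definition~\ref{john}. It stays in $B(\xi,(A+2)r)$, and
\[
\delta(\gamma(s))\ge\max\{s/A,\ \delta(x)-s\}\ge\frac{s+\delta(x)}{2A+1}.
\]
For a small $\theta>0$, define
\[
s_0=0,\qquad\rho_i=\theta\,(s_i+\delta(x)),\qquad s_{i+1}=\min\{s_i+\rho_i,\ell\},
\]
and stop at the first $m$ with $s_m=\ell$. For $i<m$ we have $s_i+\delta(x)=(1+\theta)^i\delta(x)\le(A+2)r$. Consequently
\[
m\le C(\theta,A)\log\frac{4r}{\delta(x)},\qquad\sum_{i<m}\rho_i^p\le C(p,A)\,\theta^{p-1}r^p .
\]
We fix $\theta$, depending only on $A$ and the data, so small that the following hold. The last sum is at most $r^p/4$. We have $\lambda\rho_i^p<r^p$. The balls of radius $\lambda\rho_i$ centered at $\gamma(s_i)$ and at $\gamma(s_{i+1})$ lie in $\Om\cap B(\xi,Lr)$.

Now \eqref{harnack} allows us to move between $\gamma(s_i)$ and $\gamma(s_{i+1})$ in either direction. Such a step takes time $\rho_i^p$ and costs a factor $C_H$. The part of $t'-t$ that is not used along the curve lies between $r^p/4$ and $2r^p$. Since $\delta(a)\ge r/A$, we can spend it at the point $a$, in a number of equal steps that depends only on $A$ and the data. The total factor is at most $C\,C_H^m$, which proves both inequalities.
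\end{proof}

We are ready for the main theorem.

\begin{theorem}[Boundary Harnack]\label{main}
Let $\Om\subset X$ be open, $\xi\in\partial\Om$ and $r>0$. Let $a$ be an $A$-center for $(\xi,r)$, and put $L=A+5$. Suppose that $u$ is a positive continuous parabolic minimizer in
\[
(\Om\cap B(\xi,Lr))\times(t_0-2r^p,t_0+2r^p),
\]
that $h$ is positive and $p$-harmonic in $\Om\cap B(\xi,Lr)$, and that both vanish on $\partial\Om\cap B(\xi,2r)$. Then
\[
\frac1C\,\frac{u(a,t_0-r^p)}{h(a)}\le\frac{u(x_0,t_0)}{h(x_0)}\le C\,\frac{u(a,t_0+r^p)}{h(a)}
\qquad\text{for all }x_0\in\Om\cap B(\xi,r),
\]
where $C$ depends only on $A$ and the data.
\end{theorem}

\begin{proof}
Let $V=B(\xi,2r)$, $I=(t_0-2r^p,t_0+2r^p)$ and $Q=Q_{r/2}(x_0,t_0)\Subset V\times I$. If $(x,t)\in Q$, then $t_0-r^p/2<t<t_0$. For $x\in\Om$, Lemma~\ref{chain} therefore gives
\[
u(x,t)\le C\Bigl(\frac r{\delta(x)}\Bigr)^\beta u(a,t_0+r^p),\qquad
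\frac1{u(x,t)}\le C\Bigl(\frac r{\delta(x)}\Bigr)^\beta\frac1{u(a,t_0-r^p)} .
\]
The same bounds hold for $h$, with $h(a)$ on the right. Choose $\eta\in(0,p)$ with $\beta\eta\le\alpha$, where $\alpha$ comes from Lemma~\ref{layer}. That lemma and the doubling property yield
\begin{align*}
\|u\|_{\eta,Q}&\le C\,u(a,t_0+r^p),&\|\one_\Om/u\|_{\eta,Q}&\le C/u(a,t_0-r^p),\\
\|h\|_{\eta,Q}&\le C\,h(a),&\|\one_\Om/h\|_{\eta,Q}&\le C/h(a).
\end{align*}
By Proposition~\ref{member}, Theorem~\ref{quot} applies to $(f,v)=(u,h)$ and to $(f,v)=(h,u)$. Hence, a.e.\ in $Q_{r/8}(x_0,t_0)$,
\[
u\le C\,\frac{u(a,t_0+r^p)}{h(a)}\,h\qquad\text{and}\qquad h\le C\,\frac{h(a)}{u(a,t_0-r^p)}\,u .
\]
By continuity, both inequalities hold at $(x_0,t_0)$.
\end{proof}

No thickness of $X\setminus\Om$ is required. The theorem also covers John domains, whose John center is an $A$-center for every $(\xi,r)$ with $A$ depending on $r$ and on the domain. In uniform domains the constant is independent of the scale. In the next two corollaries, $\Om$ is $A_0$-uniform, $\xi\in\partial\Om$, $L=40A_0^3+5$ and $a$ is a point as in Lemma~\ref{uniform}. The constant $C$ depends only on $A_0$ and the data.

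\begin{cor}\label{corell}
Let $0<r<\diam\Om$. If $u$ and $v$ are positive and $p$-harmonic in $\Om\cap B(\xi,Lr)$ and vanish on $\partial\Om\cap B(\xi,2r)$, then
\[
\frac{u(x)}{v(x)}\le C\,\frac{u(y)}{v(y)}\qquad\text{for all }x,y\in\Om\cap B(\xi,r).
\]
In particular, if $\Om$ is unbounded, any two positive $p$-harmonic functions in $\Om$ that vanish on $\partial\Om$ are comparable in all of $\Om$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $h=v$ and with $u$ constant in time. For the last statement let $r\to\infty$.
\end{proof}

\begin{cor}\label{corpar}
Let $0<r<\diam\Om/(2L)$. Let $u$ and $v$ be positive continuous parabolic minimizers in $(\Om\cap B(\xi,Lr))\times(t_0-2r^p,t_0+2r^p)$ that vanish on $\partial\Om\cap B(\xi,2r)$. Then
\[
\frac1C\,\frac{u(a,t_0-r^p)}{v(a,t_0+r^p)}\le\frac{u(x,t_0)}{v(x,t_0)}\le C\,\frac{u(a,t_0+r^p)}{v(a,t_0-r^p)}
\qquad\text{for all }x\in\Om\cap B(\xi,r).
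\]
\end{cor}

\begin{proof}
It suffices to find one function $h$ as in Theorem~\ref{main}, and to compare both $u$ and $v$ with it. Since $\diam\Om>2Lr$, there is a closed ball $K\subset\Om$ disjoint from $B(\xi,Lr)$. By uniformity, for large $R$ the sets $K$ and $\Om\cap B(\xi,Lr)$ lie in a single component $D$ of $\Om\cap B(\xi,R)$.

Let $h$ minimize $\int g_h^p\,d\mu$ among the functions of $N^{1,p}_0(D)$ with $0\le h\le1$ and $h=1$ on $K$. This capacitary potential is a superminimizer in $D$, and its lower semicontinuous representative is $p$-harmonic in $D\setminus K$. It is positive in $D$ by the weak Harnack inequality; see \cite[Chapters 7 and 8]{BB}. It vanishes on $\partial\Om\cap B(\xi,2r)$ because it belongs to $N_0^{1,p}(D)$.
\end{proof}

\begin{cor}\label{corA}
Let $X=\R^n$ and let $\cA$ satisfy \eqref{struct}. Then Theorem~\ref{main} and Corollaries~\ref{corell} and~\ref{corpar} hold for positive continuous weak solutions of \eqref{Aeq}, with constants depending only on $n$, $p$, $\Lambda$ and $A$ or $A_0$. In particular, the boundary Harnack inequality holds for the $p$-Laplacian in every NTA domain of $\R^n$, for every $1<p<\infty$.
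\end{cor}

\begin{proof}
The proofs above use the minimizing property in only three places. These are Proposition~\ref{member}, the interior inequality \eqref{harnack}, and the construction of $h$ in Corollary~\ref{corpar}. The first is replaced by Remark~\ref{remA} and the second by Trudinger's theorem. For the third we take the $\cA$-potential of $K$ in $D$; see \cite[Chapter 8]{HKM}.
\end{proof}

We end with two examples, which show that neither the class of functions nor the type of conclusion can be improved in general.

\begin{remark}\label{remQ}
Let $X=\R$ and $\Om=(0,\infty)$. For $\tau>1$, the function $x^\tau$ is a $Q$-quasiminimizer in $\Om$ with $Q=\tau^p/(1+p(\tau-1))$; see \cite{BB2}. This constant tends to $1$ as $\tau\to1$, but $x^\tau$ is not comparable to $x$ near $0$. Hence Theorem~\ref{main} fails for $Q$-quasiminimizers whenever $Q>1$. It therefore also fails for the De Giorgi classes of \cite{KMMP}.
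\end{remark}

\begin{remark}\label{remC}
The quotient need not have a limit at the boundary. The following example is in the spirit of the nonunique Green functions of \cite{BBEZ}. In polar coordinates $(\varrho,\theta)$, equip $\R^2$ with the length metric induced by $|d\varrho|+\varrho\,|d\theta|$ and with the measure $d\mu=d\varrho\,d\theta=|x|^{-1}dx$. This metric is bi-Lipschitz equivalent to the Euclidean one, and $|x|^{-1}$ is an $A_1$ weight. So our standing assumptions hold for every $p$, and $\Om=\R^2\setminus\{0\}$ is uniform.

Let $c(\theta)=2+\cos\theta$ and $u=c(\theta)\varrho$. Then $g_u=\max\{c,|c'|\}=c$. For $\phi\in\Lip_c(\Om)$ we have $g_{u+\phi}\ge|c+\partial_\varrho\phi|$ a.e. By convexity,
\[
\int\bigl(g_{u+\phi}^p-g_u^p\bigr)\,d\mu\ge p\iint c(\theta)^{p-1}\,\partial_\varrho\phi\,d\varrho\,d\theta=0 .
\]
Thus $u$ is $p$-harmonic in $\Om$, and by the same argument so is $h=\varrho$. Both vanish at the origin, while $u/h=2+\cos\theta$ has no limit there.
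\end{remark}

\begin{thebibliography}{99}

\bibitem{Aik} H. Aikawa, \emph{Boundary Harnack principle and Martin boundary for a uniform domain}, J. Math. Soc. Japan 53 (2001), 119--145.

\bibitem{AKSZ} H. Aikawa, T. Kilpel\"ainen, N. Shanmugalingam and X. Zhong, \emph{Boundary Harnack principle for $p$-harmonic functions in smooth Euclidean domains}, Potential Anal. 26 (2007), 281--301.

\bibitem{AS} H. Aikawa and N. Shanmugalingam, \emph{Carleson-type estimates for $p$-harmonic functions and the conformal Martin boundary of John domains in metric measure spaces}, Michigan Math. J. 53 (2005), 165--188.

\bibitem{AL} H. W. Alt and S. Luckhaus, \emph{Quasilinear elliptic-parabolic differential equations}, Math. Z. 183 (1983), 311--341.

\bibitem{AKN} B. Avelin, T. Kuusi and K. Nystr\"om, \emph{Boundary behavior of solutions to the parabolic $p$-Laplace equation}, Anal. PDE 12 (2019), 1--42.

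\bibitem{BM} M. T. Barlow and M. Murugan, \emph{Boundary Harnack principle and elliptic Harnack inequality}, J. Math. Soc. Japan 71 (2019), 383--412.

\bibitem{BaBu} R. F. Bass and K. Burdzy, \emph{A boundary Harnack principle in twisted H\"older domains}, Ann. of Math. 134 (1991), 253--276.

\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear Potential Theory on Metric Spaces}, EMS Tracts in Mathematics 17, 2011.

\bibitem{BB2} A. Bj\"orn and J. Bj\"orn, \emph{Power-type quasiminimizers}, Ann. Acad. Sci. Fenn. Math. 36 (2011), 301--319.

\bibitem{BBEZ} A. Bj\"orn, J. Bj\"orn, S. Eriksson-Bique and X. Zhou, \emph{Uniqueness and nonuniqueness of $p$-harmonic Green functions on weighted $\R^n$ and metric spaces}, preprint, 2025.

\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola and S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981), 621--640.

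\bibitem{Che} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{DS} D. De Silva and O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020), 2419--2429.

\bibitem{EK} T. Elenius and J. Kinnunen, \emph{Doubling measures, Poincar\'e inequalities and parabolic Harnack inequalities for a doubly nonlinear equation}, arXiv:2605.27665.

\bibitem{FGS} E. B. Fabes, N. Garofalo and S. Salsa, \emph{A backward Harnack inequality and Fatou theorem for nonnegative solutions of parabolic equations}, Illinois J. Math. 30 (1986), 536--565.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{GSC} P. Gyrya and L. Saloff-Coste, \emph{Neumann and Dirichlet heat kernels in inner uniform domains}, Ast\'erisque 336 (2011).

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

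\bibitem{JK} D. S. Jerison and C. E. Kenig, \emph{Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. 46 (1982), 80--147.

\bibitem{KK} J. Kinnunen and T. Kuusi, \emph{Local behaviour of solutions to doubly nonlinear parabolic equations}, Math. Ann. 337 (2007), 705--728.

\bibitem{KMMP} J. Kinnunen, N. Marola, M. Miranda jr.\ and F. Paronetto, \emph{Harnack's inequality for parabolic De Giorgi classes in metric spaces}, Adv. Differential Equations 17 (2012), 801--832; arXiv:1106.5356.

\bibitem{LLN} J. L. Lewis, N. Lundstr\"om and K. Nystr\"om, \emph{Boundary Harnack inequalities for operators of $p$-Laplace type in Reifenberg flat domains}, Proc. Sympos. Pure Math. 79 (2008), 229--266.

\bibitem{LN1} J. L. Lewis and K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 765--813.

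\bibitem{LN2} J. L. Lewis and K. Nystr\"om, \emph{Boundary behavior and the Martin boundary problem for $p$ harmonic functions in Lipschitz domains}, Ann. of Math. 172 (2010), 1907--1948.

\bibitem{MM} N. Marola and M. Masson, \emph{On the Harnack inequality for parabolic minimizers in metric measure spaces}, Tohoku Math. J. 65 (2013), 569--589; arXiv:1301.3765.

\bibitem{Tru} N. S. Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. 21 (1968), 205--226.

\end{thebibliography}

\end{document}
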